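\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Ab}{\mathrm{Ab}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Img}{\mathrm{Im}}
\newcommand{\rmods}{\mathrm{mod}\text{-}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\gm}[2]{\langle #1,#2\rangle}
\newcommand{\ol}{\overline}

\begin{document}
\title{Martin's Conjecture for Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $T$ be a complete theory of modules over a countable ring, with fewer than $2^{\aleph_0}$ countable models. We classify these models. Regarding a module $M$ as the functor $-\otimes M$, we find finitely generated functors $B_1,\dots,B_r$, depending only on $T$, such that every countable model is prime over a subobject
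$$X\oplus B_1^{(d_1)}\oplus\dots\oplus B_r^{(d_r)}$$
with $X$ finitely generated. The object $X$, up to a suitable equivalence, and the dimensions $d_i$ form a complete set of invariants, and they can be read off from the $L_1(T)$-theory of the model. This proves Martin's conjecture for modules. We also characterise the theories with few models algebraically. The main condition is that a category built from pp-types has finite representation type.
\end{abstract}

\section{Introduction}
Modules are left modules unless we say otherwise, and finite sets count as countable. We fix a countable ring $R$ and a complete first-order theory $T$ of $R$-modules. A \textbf{model} is a model of $T$.

The theory $T$ has \textbf{few models} if it has fewer than $2^{\aleph_0}$ countable models up to isomorphism. It is then \textbf{small}: it has only countably many complete types over $\emptyset$. Let $L_1(T)$ be the smallest fragment of $L_{\omega_1\omega}$ containing the first-order formulas and the conjunction of each of these types. \textbf{Martin's conjecture} asserts that, if a countable complete theory has few models, then any two countable models which satisfy the same sentences of $L_1(T)$ are isomorphic (see \cite{wagner,mt}). It is a strengthening of Vaught's conjecture, which predicts only the number of models.

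Our aim is to describe the countable models of a theory of modules with few models, and to deduce Martin's conjecture for modules. We work in a localisation $\G$ of the category $(\rmods R,\Ab)$ of additive functors on finitely presented right modules. Models are objects of $\G$, and the finitely generated objects of $\G$ correspond to pp-types. We will find finitely generated objects $B_1,\dots,B_r$ such that each countable model is prime over a subobject
\begin{displaymath}
X\oplus B_1^{(d_1)}\oplus\dots\oplus B_r^{(d_r)},\qquad X\text{ finitely generated},\quad 0\leqslant d_i\leqslant\aleph_0.
\end{displaymath}
Thus a countable model is determined by the type of one finite tuple and finitely many dimensions. The full statements are Theorems \ref{main} and \ref{martin}.

The closest earlier results assume more about the theory or about the ring.
\begin{enumerate}
\item Garavaglia \cite{garavaglia} counts the countable models of an $\omega$-stable theory of modules by decomposing them into indecomposables. For all $\omega$-stable theories, Vaught's conjecture is due to Shelah, Harrington and Makkai \cite{shm}, and Martin's conjecture to Bouscaren \cite{bouscaren}. See \cite{zhu} for a recent refinement.
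\item Newelski \cite{newelski} proves Saffe's conjecture on multiplicities of types in weakly minimal theories, and Buechler \cite{buechler} proves Vaught's conjecture for superstable theories of finite rank.
\item Puninskaya treats modules over special classes of rings. For example, over a countable serial ring a module with few models is $\omega$-stable \cite{puninskaya}.
\end{enumerate}

Outside the $\omega$-stable case countable models need not be pure-injective. The recollement of Dean and Russell \cite{dr} shows what is lost by passing to pure-injectives. For a finitely generated functor $X$, their functor $D_RX:M\mapsto(X,-\otimes M)$ gives the solution set of a pp-type. For $X\subseteq X'$, the cokernel of $D_RX'\to D_RX$ records the solutions which fail to extend. It vanishes on pure-injectives, so it lies in the kernel of the Auslander-Gruson-Jensen functor. To keep this information we study the finitely generated objects themselves, ignoring their coherent quotients. The resulting category of germs is introduced in Section 3, and its finiteness properties are proved in Sections 4 and 5.

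Several ideas come from elsewhere. The infinite sums in Section 4 are in the style of Corner \cite{corner}. Laskowski and Ulrich \cite{lu} use generic elements of completions, together with hulls similar to our prime models, to prove non-structure theorems for modules. The end of the proof of Theorem \ref{frt} adapts the Harada-Sai lemma \cite{hs}, and Theorem \ref{saffe} is an analogue of Newelski's theorem.

\section{The functor category of a small theory}
From now on $T$ is small. Hence there is a countable prime, atomic model over every finite tuple. We abbreviate ``finitely generated'' to f.g., and write $(X,N)$ for a group of morphisms.

By Auslander-Gruson-Jensen duality, the functors $M\mapsto(C,-\otimes M)$, with $C\in(\rmods R,\Ab)$ finitely presented, are those given by pp-pairs. Let $\G$ be the quotient of $(\rmods R,\Ab)$ by the localising subcategory generated by those $C$ whose pair vanishes on models. We use the following facts; see \cite{herzog,krause,psl}.
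\begin{itemize}
\item $\G$ is a locally coherent Grothendieck category with countably many coherent objects. These are closed under extensions, f.g.\ subobjects, and quotients by f.g.\ subobjects.
\item The modules on which the above pairs vanish are identified with the objects $M\in\G$ such that $\Ext^1(C,M)=0$ for all coherent $C$. Such an $M$ is a model if and only if each $(C,M)$ has the finite size prescribed by $T$, or is infinite when $T$ says so. The injective hull of a model is a model. A non-zero coherent object has a non-zero morphism to every model.
\item For coherent $C$, the morphisms $a:C\to M$ are the elements of the corresponding pp-sort of $M$. The pp conditions on $a$ are those saying that $a$ kills a given f.g.\ subobject of $C$. Modulo $T$, every formula is a Boolean combination of such conditions. So the type of $a$ and $\Ker(a)$ determine each other.
\end{itemize}
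A subobject $X$ of a model is regarded as the set of parameters whose images lie in $X$. Any monomorphism from $X$ to a model is then an elementary map.

\begin{defn}
A coherent object $C$ is \textbf{limited} if $(C,M)$ is finite for models $M$. An object is \textbf{torsion} if it is a directed union of limited objects.
\end{defn}
Limited objects have finite length and form a Serre subcategory. The torsion objects form a localising subcategory, and f.g.\ torsion objects are limited. We write $tX$ for the torsion subobject of $X$, and $\ol X=X/tX$. Let $M_0$ be the prime model and put $A=tM_0$. An elementary embedding $M_0\to M$ identifies $A$ with $tM$.

\begin{lem}\label{cog}
There is a model $\MM$ which is an injective cogenerator of $\G$, and in which a f.g.\ object $X$ embeds whenever $X$ is uniform or $tX$ embeds in $A$.
\end{lem}
\begin{proof}
Let $I_0$ be the injective hull of $M_0$, and $I_1$ that of the direct sum of representatives of the f.g.\ torsion-free objects. Since $(C,I_1)=0$ for limited $C$, the object $\MM=I_0\oplus I_1$ is a model. An embedding $tX\to A$ extends to $X\to I_0$, and together with $X\to\ol X\to I_1$ this embeds $X$. A uniform $X$ is torsion-free or is an essential extension of a limited simple object, which embeds in $M_0$. In particular all simple objects embed, so $\MM$ is a cogenerator.
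\end{proof}

\begin{lem}\label{small}
Let $X$ and $V$ be f.g.\ and let $K\subseteq X$.
\begin{enumerate}
\item $X$ has finite Goldie dimension and countably many subobjects, and $tX$ is artinian.
\item $(K,V)$ is countable. It is finite if $K$ is torsion and $tV$ embeds in $A$.
\item A morphism $K\to V^{(\aleph_0)}$ has only finitely many non-zero components.
\end{enumerate}
\end{lem}
\begin{proof}
1. By smallness, morphisms $X\to\MM$ have only countably many kernels. If $X$ contained an infinite direct sum of non-zero objects, then any set of the summands would be exactly the set killed by some such morphism. So $X$ has finite Goldie dimension. The same holds for $X/K$, so $K$ is a finite intersection of subobjects with uniform quotient. These are kernels of morphisms to $\MM$. Finally, every quotient of $tX$ has an essential socle of finite length, so $tX$ is artinian.

2. The graph of a morphism is a subobject of $X\oplus V$. In the second case $(K,V)$ is the inverse limit of the finite groups $(F,tV)$, for $F\subseteq K$ of finite length, and a countable profinite group is finite.

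3. The object $K$ is the union of its f.g.\ subobjects, and almost all components vanish on any one of these. If the claim fails, we can choose components $h_n$ and f.g.\ subobjects $K_n$ with $h_n(K_n)\neq0$ and $h_m(K_n)=0$ for $m>n$. The sums $\sum_{n\in I}h_n$, for $I\subseteq\mathbb N$, are then distinct, contrary to 2.
\end{proof}

\begin{lem}\label{isol}
Let $X$ be a subobject of a model $M$, let $a:C\to M$ with $C$ coherent, and put $X'=X+\Img(a)$. The type of $a$ over $X$ is isolated if the following hold.
\begin{enumerate}
\item $X'/X$ is coherent.
\item There are non-zero $N_1,\dots,N_s\subseteq X'$ such that a morphism from $X'$ to a model is a monomorphism whenever it is one on $X$ and kills no $N_l$.
\end{enumerate}
The converse holds when $X$ is f.g.
\end{lem}
\begin{proof}
The kernel of $X\oplus C\to X'$ is isomorphic to that of $C\to X'/X$, so it is f.g.\ by 1. We may take the $N_l$ to be images of f.g.\ subobjects of $X\oplus C$. Killing the kernel, and none of these subobjects, is expressed by a formula over $X$. By 2 this formula isolates the type.

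Conversely, let $X=\Img(b)$ and let $\chi(b,y)\wedge\bigwedge_{l=1}^s\neg\psi_l(b,y)$ isolate the type, with $\chi$ and the $\psi_l$ pp. The subobjects corresponding to the $\psi_l$ give 2. Let $\theta(b,y)$ be a pp formula true of $a$. The coset $\chi(b,M)$ is covered by $\theta(b,M)$ and the $\psi_l(b,M)$, and $\theta(b,M)$ cannot be left out. In an irredundant cover of a group by cosets, the indices are bounded in terms of the number of cosets \cite{neumann}. So the index of $(\chi\wedge\theta)(0,M)$ in $\chi(0,M)$ is bounded independently of $\theta$, and there is a least group $\theta(0,M)$. These groups correspond to a directed family of f.g.\ subobjects with union $\Ker(C\to X'/X)$. That kernel is therefore f.g.
\end{proof}

\section{The category of germs}
\begin{defn}
A subobject $O\subseteq N$ is \textbf{open} if every f.g.\ subobject of $N/O$ is coherent. For f.g.\ $X$, the group of \textbf{germs} from $X$ to $N$ is
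$$\gm XN=\varinjlim_{O\text{ open in }X}(O,N).$$
A germ is \textbf{injective} if it is represented by a monomorphism. We write $\C$ for the category of f.g.\ objects and germs, and $\C_0$ for its full subcategory of torsion-free objects.
\end{defn}
Preimages and finite intersections of open subobjects are open. In a f.g.\ object, open subobjects are f.g., openness is transitive, and a f.g.\ subobject containing an open one is open. So germs can be composed, and $\C$ is additive. Its morphism groups are countable by Lemma \ref{small}. Every germ into a torsion object is zero.

If $O$ is open in $N$ then $\gm-O=\gm-N$. If moreover $N$ is countably generated, then every morphism from $O$ to a model extends to $N$, one coherent factor at a time. By Lemma \ref{isol}, a f.g.\ subobject of a model is open in the prime model over it.

\begin{defn}
A f.g.\ object $X$ is \textbf{reduced} if every open subobject is essential and contains $tX$.
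\end{defn}
Finite direct sums and open subobjects of reduced objects are reduced. If $X$ is reduced, a germ $X\to N$ has a well-defined restriction to $tX$ and induces a germ $\ol X\to\ol N$. If the germ is injective, all its representatives are monomorphisms.

\begin{lem}\label{basic}
Every f.g.\ object has a reduced open subobject. Idempotents split in $\C$ and in $\C_0$.
\end{lem}
\begin{proof}
Among the open $O\subseteq X$ with $O\cap tX$ minimal, one of least Goldie dimension is reduced. If $e$ represents an idempotent germ on $X$, choose an open $O$ on which $e^2$ is defined and equals $e$. Then $e$ is the identity on $e(O)$, so the germs $X\to e(O)\to X$ split it.
\end{proof}

\begin{lem}\label{real}
Let $X_0\to X_1\to\cdots$ be injective germs between f.g.\ objects which embed in models. There are a countable model $M$ and compatible injective germs $X_n\to M$ which induce an isomorphism $\varinjlim\gm-{X_n}\cong\gm-M$.
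\end{lem}
\begin{proof}
We may assume that the $X_n$ are reduced. Let $P_n$ be prime over $X_n$, so that $\gm-{X_n}=\gm-{P_n}$. The given germ extends to a morphism $X_n\to P_{n+1}$. This is a monomorphism, so it extends to an elementary embedding $P_n\to P_{n+1}$. Let $M$ be the union.
\end{proof}

\section{The torsion-free germs}
In this section and the next, $T$ has few models.

\begin{lem}\label{ml}
Let $i_n:X_n\to X_{n+1}$, for $n\geqslant0$, be injective germs in $\C_0$, and let $V\in\C_0$. The images $L_n$ of the maps $\gm{X_n}V\to\gm{X_0}V$ are eventually constant.
\end{lem}
\begin{proof}
Otherwise, after passing to a subsequence, there are $g_n\in\gm{X_n}V$ whose images $g_n'$ lie in $L_n\setminus L_{n+1}$. For $\epsilon\in\{0,1\}^{\mathbb N}$, apply Lemma \ref{real} to the injective germs
$$\begin{pmatrix}1&\epsilon_ng_n\\0&i_n\end{pmatrix}:V\oplus X_n\to V\oplus X_{n+1}.$$
We obtain a countable model $M_\epsilon$ with germs $u:V\to M_\epsilon$ and $v:X_0\to M_\epsilon$ such that $v-u\sum_{j\leqslant n}\epsilon_jg'_j$ factors through $X_0\to X_{n+1}$ for every $n$.

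Suppose that two sequences which first differ at $n$ give isomorphic triples $(M_\epsilon,u,v)$. Then $ug'_n$ factors through $X_0\to X_{n+1}$. This already happens in some $V\oplus X_m$, where $u$ is the first inclusion. Projecting to $V$ gives $g'_n\in L_{n+1}$, which is false. So there are $2^{\aleph_0}$ triples. Each countable model carries only countably many, so $T$ does not have few models.
\end{proof}

\begin{lem}\label{perfect}
For $V\in\C_0$, the ring $\gm VV$ satisfies the descending chain condition on principal left ideals.
\end{lem}
\begin{proof}
Let $f_0,f_1,\ldots\in\gm VV$. We must show that the left ideals generated by the $f_{n-1}\cdots f_0$ stabilise. Extend each $f_n$ to an endomorphism of the prime model $P$ over $V$. Let $g_n:V\to P$ be the restriction of $f_{n-1}\cdots f_0$, let $K_n=\Ker(g_n)$, and let $K=\bigcup K_n$.

Call $n$ critical if $g_n(K_{n+1}\cap O)\neq0$ for every open $O\subseteq V$. For a set $I$ of critical numbers, $h_I=\sum_{n\in I}g_n$ is a well-defined morphism $K\to P$. Suppose that $I$ and $I'$ first differ at $n$, and put $O=\bigcap_{j\leqslant n}g_j^{-1}(V)$. On $K_{n+1}\cap O$ the morphisms $h_I$ and $h_{I'}$ take values in $V$ and are different. So their graphs have different intersections with $V\oplus V$. By Lemma \ref{small}, only finitely many numbers are critical.

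Hence there is $m\geqslant1$ such that, for each $k\geqslant m$, some open $O$ satisfies $K_k\cap O\subseteq K_m$. Choose an open $O_0\subseteq g_m^{-1}(V)$ for which $X_0=g_m(O_0)$ has least Goldie dimension. Then $g_m(O\cap O_0)$ is essential in $X_0$, so $f_{k-1}\cdots f_m$ is a monomorphism on $X_0$ for every $k>m$.

Repeat this with the sequence starting at $f_m$, and so on. We obtain a factorisation
$$V\to X_0\to V\to X_1\to V\to\cdots$$
of consecutive blocks of the sequence $(f_n)$, in which the germs $X_n\to X_{n+1}$ are injective. By Lemma \ref{ml}, the images of the groups $\gm{X_n}V$ in $\gm VV$ stabilise. These images are interleaved with the left ideals in question.
\end{proof}

By Bass's theorem \cite{bass}, such a ring is right perfect. It is semiperfect, its radical is nil, and each flat right module is a direct sum of f.g.\ indecomposable projectives.

\begin{thm}\label{frt}
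The category $\C_0$ is Krull-Schmidt, it has only finitely many indecomposable objects, and its endomorphism rings are semiprimary.
\end{thm}
\begin{proof}
The first claim follows from Lemmas \ref{basic} and \ref{perfect}. Suppose that $Z_0,Z_1,\ldots$ are non-isomorphic indecomposables. For each $I\subseteq\mathbb N$, Lemma \ref{real} gives a countable model $M$ with $\gm-M\cong\bigoplus_{i\in I}\gm-{Z_i}$. Since the summands have local endomorphism rings, $M$ determines $I$. This proves the second claim.

An endomorphism $f$ in $\C_0$ which can be cancelled on one side is invertible. Indeed, for some unit $u$ the element $x=uf$ is idempotent modulo the radical. So $x^n(1-x)^n=0$ for some $n$, and hence $(1-x)^n=0$.

Fix $V\in\C_0$. Its f.g.\ subobjects have bounded Goldie dimension, so they fall into finitely many isomorphism classes in $\C_0$. Let $g$ represent a germ $V\to V$. We claim that there is an open $O_0$ such that $g(O)$ is open in $g(O_0)$ for every open $O\subseteq O_0$. Otherwise there is an infinite descending chain of objects $g(O)$, none open in its predecessor. Two of them are isomorphic in $\C_0$, so the inclusion between them is an invertible germ. The smaller then contains an open subobject of the larger, a contradiction. Call $g(O_0)$ the image of $g$.

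Let $f_1,\dots,f_N$ be in the radical of $\gm VV$, and for $0\leqslant a<b\leqslant N$ let $I_{ab}$ be the image of $f_b\cdots f_{a+1}$. If $N$ is large enough in terms of $V$, Ramsey's theorem gives $a<b<c<d$ with $I_{ab}\cong I_{ad}\cong I_{cd}$. The natural germ $I_{ab}\to I_{ad}$ takes small open subobjects onto open subobjects, so it is an epimorphism in $\C_0$. The natural germ $I_{ad}\to I_{cd}$ is injective. Both are therefore invertible. Their composite factors through $f_c\cdots f_{b+1}$, so it is radical. Hence $I_{ab}\cong0$ and $f_N\cdots f_1=0$.
\end{proof}

Fix reduced representatives $Z_1,\dots,Z_q$ of the indecomposables of $\C_0$. Put $Y=\bigoplus Z_i$ and $\Lambda=\gm YY$, and let $J$ be the radical of $\Lambda$. Evaluation at $Y$ identifies additive contravariant functors on $\C_0$ with right $\Lambda$-modules.

\section{The torsion of a reduced object}
\begin{defn}
For $Z\in\C_0$ put
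$$\Omega(Z)=\varinjlim_{O\text{ open in }Z}\Ext^1(O,A).$$
This is a contravariant functor on $\C_0$, and we write $\omega c$ for the pullback of $\omega$ along a germ $c$. The classes induced from extensions by finite length subobjects of $A$ form a subfunctor $\Omega_f$.

For f.g.\ $W$ put $G(W)=(tW,A)$. For $g\in G(W)$, let $[g]\in\Omega(\ol W)$ be the class of the pushout of $0\to tW\to W\to\ol W\to0$ along $g$.
\end{defn}
The group $G(W)$ is profinite. It maps onto $(F,A)$ for each $F\subseteq tW$ of finite length, because $(-,A)=(-,M_0)$ is exact on limited objects.

\begin{lem}\label{ext}
\begin{enumerate}
\item Let $W$ be reduced and $X$ f.g., and let $g\in G(W)$, $h\in G(X)$ and $c\in\gm{\ol W}{\ol X}$. If $c$ is induced by a germ $f:W\to X$ with $g=hf$ on $tW$, then $[g]=[h]c$. The converse holds if $h$ is a monomorphism.
\item Each $\omega\in\Omega(Z)$ equals $[h]$ for some f.g.\ $X$ with $\ol X$ open in $Z$ and some monomorphism $h\in G(X)$. If $\omega\in\Omega_f(Z)$, we can take $X$ reduced with $tX$ of finite length.
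\end{enumerate}
\end{lem}
\begin{proof}
1. Let $P$ be the pushout defining $[h]$. The equation $[g]=[h]c$ says that, for some open $O\subseteq W$, a morphism $O\to P$ restricts to $g$ and induces $c$. If $h$ is a monomorphism then $X$ is open in $P$, since $P/X$ is torsion.

2. Represent $\omega$ by $0\to A\to P\to O\to0$ and choose a f.g.\ $X\subseteq P$ mapping onto $O$. In the second case we can choose $tX$ of finite length. Then the image in $O$ of a reduced open subobject of $X$ is still open.
\end{proof}

For a subfunctor $N\subseteq\Omega$ and a reduced $W$, put $G_N(W)=\{g\in G(W):[g]\in N\}$. If $N$ is f.g., it is generated by a single class $[h]$ as in Lemma \ref{ext}(2). Then $G_N(W)$ consists of the morphisms $hf|_{tW}$ with $f\in\gm WX$, so it is \emph{finite} by Lemma \ref{small}(2).

A \textbf{test} is a pair $(W,F)$ with $W$ reduced and $F\subseteq tW$ of finite length. Its \textbf{value} on $N$ is the number of restrictions $g|_F$ with $g\in G_N(W)$.

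\begin{lem}\label{tree}
Let $\N$ be a non-empty set of countably generated subfunctors of $\Omega$, and let $\T$ be a set of tests. There are $N\in\N$ and a finite $\T_0\subseteq\T$ with the following property: if $N\subseteq N'\in\N$ and $N'$ has the same values as $N$ on $\T_0$, then it has the same values on $\T$.
\end{lem}
\begin{proof}
Otherwise we build a binary tree of pairs $(N,\T_0)$. The successors of $(N,\T_0)$ are $(N,\T_1)$ and $(N',\T_1)$, where $N'$ violates the property and $\T_1$ is $\T_0$ together with a test distinguishing $N$ from $N'$. The unions along the branches are $2^{\aleph_0}$ countably generated subfunctors, any two of which are distinguished by a test.

Let $N$ be one of them, with generators represented in $\Ext^1(O_n,A)$ for $n\geqslant0$. In the corresponding extension of $\bigoplus O_n$ by $A$, choose an increasing chain of f.g.\ subobjects $X_n$ with images $O_0\oplus\dots\oplus O_n$. These embed in $\MM$, so Lemma \ref{real} gives a countable model $M$. By Lemma \ref{ext}(1), the value of $(W,F)$ on $N$ is the size of the image of $(W,M)\to(F,M)$. So we have $2^{\aleph_0}$ countable models, a contradiction.
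\end{proof}

\begin{lem}\label{noeth}
The functor $\Omega_f$ is noetherian.
\end{lem}
\begin{proof}
Suppose that $\Gamma\subseteq\Omega_f$ is countably generated but not f.g. Since $J$ is nilpotent, the semisimple module $\Gamma/\Gamma J$ has infinite length. Let $\N$ consist of the $N$ with $\Gamma J\subseteq N\subseteq\Gamma$ and $N/\Gamma J$ of finite length. These are countable. Let $\T$ consist of the tests $(W,tW)$ with $tW$ of finite length.

Take $N$ and $\T_0$ as in Lemma \ref{tree}. The finite groups $G_\Gamma(W)$, for $W$ occurring in $\T_0$, generate together with $N$ some $P\in\N$. Choose $N'\in\N$ with $N'\neq N$ and $N'\cap P=N$. Then $N$ and $N'$ have the same values on $\T_0$. By Lemma \ref{ext}(2), an element of $N'$ outside $N$ provides a test in $\T$ which distinguishes them. This is a contradiction.
\end{proof}

\begin{thm}\label{saffe}
If $X$ is reduced then $tX$ has finite length.
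\end{thm}
\begin{proof}
Suppose that $X_0$ is a counterexample.

\emph{Step 1: a minimal counterexample.} Since $tX_0$ is artinian, it has a subobject $Q$ which is minimal with the following property: $Q$ has infinite length, and its quotient by some finite length subobject is isomorphic to $tX$ for a reduced $X$. Fix such an $X$. In this proof $F$, $F_0$ and $F_1$ denote finite length subobjects of $tX$, and $W$ denotes a reduced object.

If $f:W\to X/F$ is a germ, then $f(tW)$ has finite length or equals $tX/F$. To see this, let $K$ be the kernel of $f$ on $tW$. Every open subobject of $W/K$ contains $t(W/K)\cong f(tW)$. So $f(tW)$ is the torsion of a reduced object, and the minimality of $Q$ applies.

Let $\E(W)\subseteq\gm{\ol W}{\ol X}$ be the group of germs $c$ induced by some $f:W\to X/F$, with $F$ varying. Since germs into torsion objects vanish, $c$ determines $f$ up to enlarging $F$. Call $c$ \textbf{null} if $f(tW)$ has finite length. The null elements form a subgroup, and the following hold.
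\begin{itemize}
\item[(a)] If $c$ is null then $[g]c\in\Omega_f$ for all $g\in G(X)$. Indeed $c$ lifts to $X/F$ for large $F$, so the pullback of the extension $X$ along $c$ is induced from an extension by $F$.
\item[(b)] If $e\in\E(X)$ and $c\in\E(W)$ then $ec\in\E(W)$, and $ec$ is null if and only if $e$ or $c$ is. This is because non-null elements give epimorphisms on torsion.
\end{itemize}

\emph{Step 2: generic elements.} Let $\N$ be the set of f.g.\ subfunctors of $\Omega$ containing $\Omega_f$. It is non-empty by Lemma \ref{noeth}. Let $N\in\N$ be generated by $[h]$, where $V$ is f.g.\ and $h:tV\to A$ is a monomorphism. Call $g=(g_1,\dots,g_k)\in G(X^k)$ \textbf{generic} if $g^{-1}(h(tV))$ has finite length.

Generic elements are dense. Indeed, let $K\subseteq tX^k$ have infinite length. The image of $G(X^k)$ in $(K,A)$ is infinite, whereas $(K,tV)$ is finite. So $\{g:g(K)\subseteq h(tV)\}$ is a closed subgroup of infinite index. There are countably many $K$, and Baire's theorem applies. A generic $g$ has the following property.
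\begin{itemize}
\item[(c)] Let $a\in G(W)$ and $c_i\in\gm{\ol W}{\ol X}$ satisfy $[a]-\sum[g_i]c_i\in N$. Then each $c_i$ lies in $\E(W)$, and it is null if $a=0$.
\end{itemize}
To prove this, write $[a]=[h]d+\sum[g_i]c_i$, and let $L$ be the kernel of $(h,g):tV\oplus tX^k\to A$. By Lemma \ref{ext}(1), $(d,c_1,\dots,c_k)$ is induced by a germ $W\to(V\oplus X^k)/L$, which kills $tW$ if $a=0$. The projection of $L$ to $X^k$ lies in some $F^k$, so we may compose with the projections to $X/F$.

\emph{Step 3: suppose that $\E(X)$ is finite modulo null elements.} Take representatives $c_i$, induced by germs $f_i:X\to X/F_0$. Apply Lemma \ref{tree} to $\N$ and the tests of the form $(X,F)$, obtaining $N$ and $\T_0$. Let $F$ contain the subobjects occurring in $\T_0$. Choose $F_1\supseteq F_0$ with $f_i(F)\subseteq F_1/F_0$ for all $i$, and a generic $g\in G(X)$ which kills $F_1$. Let $N'$ be generated by $N$ and $[g]$.

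If $a\in G_{N'}(X)$, then (c) and (a) give $a-gf_i\in G_N(X)$ for some $i$. As $gf_i$ kills $F$, the subfunctors $N$ and $N'$ have the same values on $\T_0$. But $g\notin G_N(X)$ by (c), since the identity is not null. The finite groups $G_N(X)\subsetneq G_{N'}(X)$ are distinguished by restriction to a large finite length subobject of $tX$. This is a contradiction.

\emph{Step 4: suppose that $\E(X)$ is infinite modulo null elements.} Apply Lemma \ref{tree} to $\N$ and all tests, obtaining $N$ and $\T_0$. Let $(g_1,g_2)$ be generic. For $e\in\E(X)$, let $N_e$ be generated by $N$ and $\omega_e=[g_1]+[g_2]e$.

Suppose that $a\in G_{N_e}(W)\cap G_{N_{e'}}(W)$, where $e-e'$ is not null. Modulo $N$ we have $[a]\equiv\omega_ec\equiv\omega_{e'}c'$ for some $c$ and $c'$. By (c), these lie in $\E(W)$, and $c-c'$ and $ec-e'c'$ are null. By (b), $(e-e')c$ is null, and hence so are $c$ and $ec$. By (a), $a\in G_N(W)$.

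All the $N_e$ lie in one f.g.\ subfunctor, so for fixed $W$ all the groups $G_{N_e}(W)$ lie in one finite group. Thus only finitely many classes of $e$ have $G_{N_e}(W)\neq G_N(W)$. We can therefore choose $e$ so that $N_e$ and $N$ have the same values on $\T_0$.

It remains to find a test which distinguishes them. By (c), $\omega_e\notin N$. Let $e$ be induced by $f:O\to X/F$, and let $X_e\subseteq O\oplus X$ be the pullback of $f$ and $X\to X/F$. It is an extension of $O$ by $F$. Let $W$ be a reduced open subobject of $X_e$. Its image in $O$ is open, so it contains $tX$, and hence $\ol W$ is open in $\ol X$. The restriction $a$ of $(g_1,g_2)$ to $tW$ has $[a]=\omega_e$. So $G_N(W)\subsetneq G_{N_e}(W)$, and some test distinguishes these finite groups. This contradiction completes the proof.
\end{proof}

\section{The basis of a countable model}
Two uniform objects are \textbf{equivalent} if they have isomorphic non-zero subobjects. A coherent uniform object is \textbf{loose} if it has no simple subobject with finite endomorphism ring. Loose objects are torsion-free.

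\begin{lem}\label{loose}
If $T$ has few models, there are only finitely many loose objects up to equivalence.
\end{lem}
\begin{proof}
Suppose that there are infinitely many classes. For the $i$-th class let $V_i=S^2$ if the class contains a simple object $S$, and otherwise let $V_i$ be any member. For $I\subseteq\mathbb N$, let $M_I$ be the union of an elementary chain of prime models over the objects $\bigoplus_{i\in I,\,i\leqslant n}V_i$. It suffices to show that $V=V_j$ does not embed in $M_I$ when $j\notin I$.

If it does, it embeds in the prime model over one of the finite sums $X$. The objects $X$ and $V$ have no isomorphic non-zero subobjects. So their sum is direct, and every non-zero subobject of $X\oplus V$ meets $X$ or $V$. Take $N_1,\dots,N_s\subseteq X\oplus V$ as in Lemma \ref{isol}.

There is a morphism $V\to\MM$ with non-zero kernel which kills none of the non-zero $N_l\cap V$. If $V=S^2$, this holds because $V$ has infinitely many simple subobjects. Otherwise, the intersection $N$ of the non-zero $N_l\cap V$ has a proper non-zero subobject $N'$, and we take a morphism which kills $N'$ but not $N$. Together with an embedding $X\to\MM$, this contradicts Lemma \ref{isol}.
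\end{proof}

For the rest of this section we assume only that $T$ is small and that the conclusions of Theorems \ref{frt} and \ref{saffe} and Lemmas \ref{noeth} and \ref{loose} hold. Choose pairwise inequivalent coherent uniform objects $U_1,\dots,U_p$ which represent the loose objects and the coherent simple subobjects of $Y$. Let $B_1,\dots,B_r$ be the list $Z_1,\dots,Z_q,U_1,\dots,U_p$.

\begin{defn}
A \textbf{core} is a reduced object $X$ such that every germ $X\to X$ which is a monomorphism on $tX$ is invertible. A \textbf{basis} of a countable model $M$ is a subobject
$$D'=D\oplus\bigoplus_\beta U_\beta,\qquad D=X\oplus\bigoplus_\alpha Z_\alpha,$$
where $X$ is a core, each $Z_\alpha$ is a copy of some $Z_i$, we have $\gm-D=\gm-M$, and $(U_\beta)$ is a maximal family of copies of the $U_j$ for which the sum is direct.
\end{defn}

\begin{lem}\label{basis}
Every countable model $M$ has a basis. Suppose that a basis has core $X$, that $X'$ is a core, and that $c:X'\to M$ is a morphism whose germ has invertible $X$-component. Then $c$ is a monomorphism, and replacing $X$ by $c(X')$ gives another basis.
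\end{lem}
\begin{proof}
Identify $tM$ with $A$. Write $M$ as the union of a chain of f.g.\ subobjects, and let $X_n$ be a reduced open subobject of the $n$-th one. Then $\gm-M=\varinjlim\gm-{X_n}$. Let $h_n:tX_n\to A$ be the inclusion. The subfunctors generated by the $[h_n]$ increase, and they lie in $\Omega_f$ by Theorem \ref{saffe}. By Lemma \ref{noeth} we may assume that they all equal some $\Gamma$.

Take a projective cover of $\Gamma$. By Lemma \ref{ext}(2), it is given by a class $[h]$, with $X$ reduced and $h\in G(X)$ a monomorphism. We claim that $X$ is a core. Let $f:X\to X$ be a monomorphism on $tX$. The endomorphism ring of $tX$ is finite, so after taking a power we may assume that $f$ is the identity on $tX$. The induced germ $\ol f$ satisfies $[h]\ol f=[h]$, so it is invertible. By Lemma \ref{ext}(1), its inverse is induced by some $f':X\to X$. The germs $ff'-1$ and $f'f-1$ factor through $tX$, so they are zero.

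Lemma \ref{ext}(1) gives germs $s_0:X\to X_0$ and $r_n:X_n\to X$ compatible with the embeddings of the torsion subobjects in $A$. Let $s_n:X\to X_n$ be the composite of $s_0$ with $X_0\to X_n$. Then $r_ns_n$ is invertible, and we may assume that it is $1$. The idempotent $1-s_nr_n$ kills $tX_n$, so it factors through $\ol{X_n}$. Hence $X$ has a complement in $X_n$ which is isomorphic to an object of $\C_0$. The cokernel of $\gm-X\to\gm-M$ is therefore a direct limit of functors represented by objects of $\C_0$. So it is $P\otimes_\Lambda\gm-Y$ for a flat module $P$. By Bass's theorem it is a direct sum of functors $\gm-{Z_\alpha}$. This yields a morphism $D=X\oplus\bigoplus Z_\alpha\to M$ inducing $\gm-D\cong\gm-M$.

Any such morphism is a monomorphism. Indeed, let $D_0$ be a finite subsum, with image $V\subseteq M$. The germ of the inclusion $V\to M$ lifts to $D$, and the composite $D_0\to V\to D$ must be the germ of the inclusion. So $D_0\to M$ has an injective germ, and $D_0$ is reduced. Zorn's lemma now supplies the $U_\beta$.

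For the last claim, $D_c=X'\oplus\bigoplus Z_\alpha\to M$ again induces an isomorphism on germs, so it is a monomorphism. The intersection $D\cap D_c$ contains every $Z_\alpha$ and open subobjects of both $X$ and $c(X')$. It is thus essential in both $D$ and $D_c$, so the same family $(U_\beta)$ serves for $D_c$.
\end{proof}

\begin{thm}\label{prime}
A countable model is atomic, and hence prime, over any basis.
\end{thm}
\begin{proof}
Let $V\subseteq M$ be f.g.\ and put $V'=D'+V$. We check the two conditions of Lemma \ref{isol}.

By Lemma \ref{small}(3), $V\cap D'$ lies in a finite subsum $D_0$ of $D'$, so $(V+D_0)\cap D'=D_0$. Since $\gm-D=\gm-M$, the f.g.\ object $V+D_0$ has an open subobject inside $D$, and hence inside $D_0$. So $V'/D'\cong(V+D_0)/D_0$ is coherent.

Let $N\subseteq V'$ be non-zero with $N\cap D'=0$. It embeds in $V'/D'$, so it contains a coherent uniform object $U$. Suppose that $U$ is equivalent to $U_j$. An embedding in $U$ of a non-zero f.g.\ subobject of $U_j$ extends to a monomorphism $U_j\to M$ whose image meets $D'$ trivially. This contradicts maximality.

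So $U$ contains a simple object $S$, with finite endomorphism ring, which embeds in no $B_i$. Since $S$ embeds in $V'/D'$, there are finitely many possibilities for it. For each of them $(S,D')=(S,X)$ and $(S,V'/D')$ are finite, by finiteness of Goldie dimension. Thus $V'$ contains only finitely many copies of these $S$, and every $N$ as above contains one of them. These copies serve as the $N_l$.
\end{proof}

To define the multiplicities in a basis by sentences, we need one more finiteness property. For f.g.\ $V$ and reduced $Z$, let $H(V,Z)$ be the group of morphisms to $Z$ from essential open subobjects of $V$, two being identified if they agree on an essential subobject. It is a left $\gm ZZ$-module.

\begin{lem}\label{H}
The $\Lambda$-module $H(V,Y)$ is noetherian. Hence each $H(V,Z_i)$ is noetherian over $\gm{Z_i}{Z_i}$.
\end{lem}
\begin{proof}
By restricting to an essential finite direct sum of f.g.\ uniform subobjects, we may assume that $V$ is uniform. Suppose that $r_1,r_2,\ldots\in H(V,Y)$ and that no $r_n$ lies in the submodule generated by its predecessors. Represent them on non-zero open subobjects $V_1\supseteq V_2\supseteq\cdots$. As $r_1\neq0$, it is a monomorphism, and we regard $V_n$ as a subobject of $Y^n$ through $(r_1,\dots,r_n)$.

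For f.g.\ $X$, let $\tau X$ be the intersection of $tX$ with all open subobjects. This is functorial in $X$. It equals $tO$ for any reduced open $O$, so it has finite length, and $X/\tau X$ has a torsion-free open subobject. Define $V_n^+\subseteq Y^n$ by $V_n^+/V_n=\tau(Y^n/V_n)$, and put $K_n=Y^n/V_n^+$. Each $K_n$ is isomorphic in $\C$ to an object of $\C_0$, and the projections induce morphisms $K_{n+1}\to K_n$.

Modules over a semiprimary ring satisfy the descending chain condition on f.g.\ submodules \cite{bjork}. So the images of $\gm Y{K_n}\to\gm Y{K_1}$ stabilise. Hence for some $m$, with $n=m+1$, there is a germ $\sigma:K_m\to K_n$ over $K_1$.

Let $P$ be the pullback of $K_n\to K_1\leftarrow Y$. The kernel of the natural morphism $Y^n\to P$ lies in $V_n^+$ and meets $V_n$ trivially. It is therefore torsion, and so zero. The cokernel is $V_1^+$ modulo the image of $V_n^+$, which is coherent. So $Y^n$ is open in $P$, and the germ $Y^m\to P$ given by $\sigma$ and the first projection comes from a germ $e:Y^m\to Y^n$.

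On an essential subobject of $V$, both $e\circ(r_1,\dots,r_m)$ and $(r_1,\dots,r_n)$ give the morphism $(0,r_1)$ to $P$. So they agree there, and $r_n\in\Lambda r_1+\dots+\Lambda r_m$. This is a contradiction.
\end{proof}

\begin{lem}\label{sent}
Let $X$ be a core, let $B$ be one of the $B_i$, and let $k\geqslant1$ be finite. There is a sentence $\Phi$ of $L_1(T)$ such that, for every countable model $M$ and every basis of $M$ with core $X$, we have $M\models\Phi$ if and only if $B$ occurs at least $k$ times in the basis.
\end{lem}
\begin{proof}
Put $V=B^k$. If $B$ is one of the $Z_i$, let $H_l\subseteq H(V,Z_l)$ be the submodule given by the radical germs $V\to Z_l$. If $B$ is one of the $U_j$, let $H_l=H(V,Z_l)$. By Lemma \ref{H}, the modules $H_1,\dots,H_q$ are generated by finitely many morphisms $r_s:V_0\to Z_{l(s)}$, defined on a common essential open $V_0\subseteq V$. In the first case we choose them with radical germs. Let $\Phi$ say:
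\begin{quote}
there is a monomorphism $(c,z):X\oplus V_0\to M$ such that $(c,z+\sum_sw_sr_s)$ is a monomorphism whenever each $w_s:Z_{l(s)}\to M$ is a sum of at most two monomorphisms.
\end{quote}
The empty sum is allowed.

This is expressible in $L_1(T)$. The monomorphisms from a f.g.\ object, if there are any, are the realisations of one complete type in a pp-sort. By smallness, a realisation $b$ is represented by a real tuple $a$ whose type over $b$ is isolated. In every model, the realisations of $\mathrm{tp}(b)$ are then exactly the classes of realisations of $\mathrm{tp}(a)$. Moreover, composition with a fixed morphism of f.g.\ objects is the restriction of a pp-definable function, since that morphism lifts to suitable coherent objects mapping onto them.

Suppose that $B$ occurs at least $k$ times, and let $c$ and $z$ be the inclusions. If $B=Z_i$, then the $V$-component of the germ $z+\sum w_sr_s$ is the identity plus a radical germ. So $(c,z+\sum w_sr_s)$ has an injective germ, and its domain is reduced. If $B=U_j$, then $\sum w_sr_s$ maps an essential subobject of $V_0$ into $D$, while $z(V_0)\cap D=0$. In both cases $\Phi$ holds.

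Now suppose that $B$ occurs $d<k$ times, and let $(c,z)$ be a monomorphism. The $X$-component of $c$ is a monomorphism on $tX$, so it is invertible. By Lemma \ref{basis} we may assume that $c$ is the inclusion of the core. Write $y_\alpha$ for the inclusion of $Z_\alpha$. We claim that, on some non-zero $V'\subseteq V_0$,
\begin{equation}\label{dep}
z=ca+\sum_\alpha y_\alpha\rho_\alpha,
\end{equation}
where $a:V'\to X$, the sum is finite, and each $\rho_\alpha$ represents an element of the appropriate $H_l$.

If $B=Z_i$, decompose the germ of $z$ in $\gm VD$. Its components in the $Z_\alpha\not\cong B$ are radical. Let $z_B:B^k\to B^d$ collect the components in the copies of $B$. Since $\gm BB$ is local and $d<k$, there is a non-zero idempotent germ $\pi$ on $V$ with $z_B\pi$ radical. It is the identity on a non-zero subobject, and this gives (\ref{dep}).

If $B=U_j$, then $z^{-1}(D')$ is essential in $V_0$, by the maximality argument in the proof of Theorem \ref{prime}. Decompose $z$ on a f.g.\ essential subobject of $z^{-1}(D')$, which is open because $V$ is coherent. The components in the $U_\beta$ inequivalent to $B$ have essential kernels, and the component in $B^d$ has non-zero kernel. Take $V'$ to be the intersection of these kernels.

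Write $\rho_\alpha=\sum_se_{\alpha s}r_s$ in $H_l$, with $e_{\alpha s}\in\gm{Z_l}{Z_l}$. Let $w_s:Z_{l(s)}\to M$ represent the germ $-\sum_\alpha y_\alpha e_{\alpha s}$, taking $w_s=0$ if $Z_{l(s)}$ does not occur in the basis. If it does occur, with inclusion $y$, then one of $w_s$ and $w_s+y$ has invertible $y$-component and is a monomorphism. So $w_s$ is a sum of at most two monomorphisms. By (\ref{dep}), $z+\sum w_sr_s$ agrees with $ca$ on a non-zero subobject. Hence $\Phi$ fails.
\end{proof}

\section{The main theorem and its consequences}
Here $T$ is again an arbitrary complete theory of modules over a countable ring.

\begin{thm}\label{main}
The following are equivalent.
\begin{enumerate}
\item $T$ has fewer than $2^{\aleph_0}$ countable models.
\item $T$ is small and:
\begin{enumerate}
\item $\C_0$ has semiprimary endomorphism rings and finitely many indecomposable objects;
\item $\Omega_f$ is noetherian, and the torsion of every reduced object has finite length;
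\item there are finitely many loose objects up to equivalence.
\end{enumerate}
\item $T$ is small, and there are f.g.\ objects $B_1,\dots,B_r$ of $\G$ such that every countable model is prime over a subobject $X\oplus B_1^{(d_1)}\oplus\dots\oplus B_r^{(d_r)}$, with $X$ f.g.\ and each $d_i\leqslant\aleph_0$.
\item $T$ has countably many countable models.
\end{enumerate}
\end{thm}
\begin{proof}
\emph{1 implies 2:} This is Theorems \ref{frt} and \ref{saffe} and Lemmas \ref{noeth} and \ref{loose}.

\emph{2 implies 3:} Since idempotents split, $\C_0$ is Krull-Schmidt. Apply Lemma \ref{basis} and Theorem \ref{prime}.

\emph{3 implies 4:} By Lemma \ref{small}, there are countably many such direct sums up to isomorphism. An isomorphism between subobjects of models is elementary, and prime models over countable sets are unique.

\emph{4 implies 1:} This is clear.
\end{proof}

\begin{thm}[Martin's conjecture for modules]\label{martin}
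Suppose that $T$ has fewer than $2^{\aleph_0}$ countable models. For countable models $M$ and $M'$, with any choice of bases, the following are equivalent.
\begin{enumerate}
\item $M\cong M'$.
\item $M$ and $M'$ satisfy the same sentences of $L_1(T)$.
\item The two cores are isomorphic in $\C$, and each $B_i$ occurs equally often in the two bases.
\end{enumerate}
\end{thm}
\begin{proof}
Clearly 1 implies 2. Let $X$ and $X'$ be the cores.

\emph{2 implies 3:} The two models realise the same types, so $X$ embeds in $M'$. Since the $Z_i$ are torsion-free, the $X'$-component of this embedding is a germ $X\to X'$ which is a monomorphism on $tX$. There is a similar germ $X'\to X$. Both composites are invertible, so $X\cong X'$ in $\C$. By Lemma \ref{basis} we may assume that $X=X'$, without changing the multiplicities. These then agree by Lemma \ref{sent}.

\emph{3 implies 1:} Again we may assume that $X=X'$. The two bases are then isomorphic, and $M$ and $M'$ are prime over them by Theorem \ref{prime}.
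\end{proof}

\begin{rmk}
Every formula of $L_1(T)$ has quantifier rank below $\omega+\omega$. So, when $T$ has few models, any two non-isomorphic countable models are distinguished by a sentence of such a rank.
\end{rmk}

\begin{rmk}
Suppose that the class of models of $T$ is closed under products. Then there are no non-zero limited objects, so $\C_0=\C$, condition 2(b) of Theorem \ref{main} is vacuous, and every core is zero. If such a theory has few models, its countable models are classified by the dimensions $d_1,\dots,d_r$ alone.
\end{rmk}

\end{document}
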